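\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\Large\textbf{REGULARITY AND MULTIPLICITY ONE FOR PHASE TRANSITIONS WITH FIXED CONTACT ANGLE}}
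\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove boundary regularity for the sharp interface limit of the Allen--Cahn energy with a boundary contact term, for critical points of bounded energy and bounded Morse index and for every contact angle other than $\pi/2$. In any smooth bounded domain of $\R^n$, $n\geq3$, the limit is a minimal hypersurface which is smooth up to the boundary and satisfies Young's law pointwise, outside a closed set of dimension at most $n-6$. In particular there are no singularities when $n\leq5$. We also show that the limit always has multiplicity one, and that energy can accumulate on the boundary only where the boundary has zero mean curvature. No non-concentration assumption is made.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a smooth bounded domain with outward unit normal $\nu$. This paper concerns equilibria of the Allen--Cahn equation with a non-linear Robin condition,
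\begin{equation}\label{eq:AC}
\begin{cases}
\eps^2\Delta u=W'(u)&\text{in }\Omega,\\
\eps\,\nabla u\cdot\nu=-\sigma'(u)&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $W$ is a double-well potential with wells at $\pm1$. These are the critical points of Cahn's energy \cite{C77} for a two-phase fluid in a container,
\begin{equation}\label{eq:E}
E_\eps(u)=\int_\Omega\frac{\eps|\nabla u|^2}{2}+\frac{W(u)}{\eps}\,dx+\int_{\partial\Omega}\sigma(u)\,d\cH^{n-1}.
\end{equation}
Young's law predicts that, as $\eps\to0$, the transition layer becomes a minimal hypersurface which meets $\partial\Omega$ at the angle $\theta$ given by
\[
\cos\theta=\frac{\sigma(1)-\sigma(-1)}{c_0},\qquad c_0=\int_{-1}^1\sqrt{2W(s)}\,ds.
\]

For minimisers the prediction follows from the $\Gamma$-convergence theorem of Modica \cite{M87} and the regularity theory of \cite{Ta77,DePM15}. General critical points were studied by Kagaya and Tonegawa \cite{KT18}. Our starting point is the work of Marshall-Stevens, Takada, Tonegawa and Workman \cite{MTTW24} on the gradient flow of \eqref{eq:E}. They show that the limit is a varifold with contact angle $\theta$ in the weak sense of \cite{KT17}, on the hypothesis that neither the discrepancy nor the energy concentrates on $\partial\Omega$. Even for equilibria, and even granting this hypothesis, the weak condition is far from Young's law. Two half-hyperplanes which leave a flat wall symmetrically from a common edge satisfy it whatever their angle. It also gives no control on the multiplicity of the interface, and no regularity of the contact line is known to follow from it.

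Away from $\partial\Omega$, regularity is restored by a bound on the Morse index. The limit is a stationary integral varifold by Hutchinson and Tonegawa \cite{HT00}. For stable solutions it is smooth outside a set of codimension seven by Tonegawa and Wickramasekera \cite{TW12,W14}, and Guaraco \cite{G18} extended this to bounded index as the basis of the Allen--Cahn min-max theory. Higher multiplicity is allowed in all of these results.

Less is known at the boundary. In the Neumann case $\sigma=0$, interfaces may cluster \cite{dPKW08} or collapse onto $\partial\Omega$ \cite{MNW07}. Li, Parise and Sarnataro \cite{LPS26} recently proved that limits of stable Neumann solutions are curvature varifolds, are stationary across the set where they touch $\partial\Omega$, and have no classical tangent cones outside a null set; they announce boundary regularity for a later paper. For $\theta\neq\pi/2$ there are Allard type theorems near a single half-hyperplane of multiplicity one \cite{DEGL,Wa24}. There is also the recent theory of Wang and Zhang \cite{WZ26} for stable capillary hypersurfaces in a half-space, which assumes that the singular set is already known to be $\cH^{n-3}$-null. The hypotheses of these theorems were not known for limits of \eqref{eq:AC}.

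Here we prove the counterpart of the Tonegawa--Wickramasekera theorem at the contact line, for every $\theta\neq\pi/2$ and every smooth domain. One conclusion has no interior counterpart: the limit always has multiplicity one.

\subsection{Notation}

\begin{itemize}
\item We assume $n\geq3$ and put $m=n-1$ and $\HH=\{x_n>0\}$. The boundary of a domain is called the \emph{wall}. We write $t$ for the distance to the wall and, near the wall, $\nn=\nabla t$. Vectors orthogonal to $\nn$ are \emph{horizontal}, and $\nabla^\top$ is the horizontal gradient. A vector field is \emph{tangential} if it is horizontal on the wall. In Fermi coordinates $(x',t)$ the Euclidean metric is $g_{jk}(x',t)\,dx^jdx^k+dt^2$.

\item Near the wall we write a unit vector as $N=\sin\beta\,\omega+\cos\beta\,\nn$, with $\beta\in[0,\pi]$ and $\omega$ a horizontal unit vector. For a function $u$ this is applied to $N=\nabla u/|\nabla u|$.

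\item We put $R=\sqrt{2W}$ and $\Phi(s)=\int_{-1}^sR$. When a solution $u$ is given, $R$ also stands for $R(u)$.

\item Our varifolds are oriented, that is, they are Radon measures on $\R^n\times\mathbb S^{n-1}$. The weight is $\|V\|$, we write $\spt V$ for its support, and $\delta V(X)=\int(I-N\otimes N):\nabla X\,dV$. The multiplicity one varifold of a hypersurface $\Sigma$ is $|\Sigma|$; identities involving $|\Sigma|$ ignore the orientation.
\end{itemize}

\subsection{Setting}

The following assumptions are in force throughout.

\begin{enumerate}
\item[(A1)] $W\in C^\infty(\R)$ is non-negative, $W(\pm1)=0$, and $W$ has exactly three critical points $-1<\gamma<1$, all non-degenerate.
\item[(A2)] $\sigma\in C^\infty(\R)$ satisfies $|\sigma'|\leq c_1R$ on $[-1,1]$ for some $c_1<1$, and $\sigma(1)\neq\sigma(-1)$.
\item[(A3)] $u_i\in C^\infty(\overline\Omega)$ solves \eqref{eq:AC} with $\eps=\eps_i\to0$, and $|u_i|\leq1$.
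\item[(A4)] The energies $E_{\eps_i}(u_i)$ and the Morse indices of the $u_i$ are bounded.
\end{enumerate}
The Morse index is that of the second variation
\[
Q(f)=\int_\Omega|\nabla f|^2+\eps^{-2}W''(u)f^2+\eps^{-1}\int_{\partial\Omega}\sigma''(u)f^2,\qquad f\in H^1(\Omega).
\]
We call $u$ \emph{stable} in an open set $O\subset\R^n$ if $Q(f)\geq0$ whenever $\spt f\subset O$. After adding a constant to $\sigma$, and changing the sign of $u$ if necessary, we may suppose that $\sigma\geq0$ on $[-1,1]$ and $0<\theta<\pi/2$.

\begin{rem}
The inequality in (A2) is the one used in \cite{KT18,MTTW24}. We do not require the special choice $\sigma=\cos\theta\,\Phi$, so the profile at the contact line need not be one-dimensional.
\end{rem}

The energy density, the discrepancy and the varifold of $u_i$ are
\[
e_i=\frac{\eps_i|\nabla u_i|^2}{2}+\frac{W(u_i)}{\eps_i},\qquad
\xi_i=\frac{\eps_i|\nabla u_i|^2}{2}-\frac{W(u_i)}{\eps_i},
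\]
\[
V_i(\phi)=\frac1{c_0}\int_\Omega\phi\Big(x,\frac{\nabla u_i}{|\nabla u_i|}\Big)\eps_i|\nabla u_i|^2\,dx.
\]
We pass to a subsequence along which $V_i\rightharpoonup V$ and $u_i\to u_\infty\in BV(\Omega;\{\pm1\})$ in $L^1(\Omega)$. Note that $V$ records any energy which accumulates on the wall.

\begin{defn}\label{def:reg}
A point $x\in\overline\Omega$ is \emph{regular} if, in a neighbourhood of $x$, either $V=0$ or one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $V=k|\Sigma|$, where $k>0$ is a constant and $\Sigma\subset\overline\Omega$ is a smooth embedded minimal hypersurface without boundary.
\item $V=|\Sigma_1|$ or $V=|\Sigma_1|+|\Sigma_2|$, where the $\Sigma_j$ are smooth embedded minimal hypersurfaces, disjoint in $\Omega$, with smooth boundaries $\partial\Sigma_j=\Sigma_j\cap\partial\Omega$ containing $x$. Each $\Sigma_j$ separates the two phases, and its unit normal $N$ pointing into $\{u_\infty=1\}$ satisfies Young's law
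\[
N\cdot\nn=\cos\theta\quad\text{on }\partial\Sigma_j.
\]
\end{enumerate}
The other points form the closed set $\sing V$. The sheets in (a) and (b) fit together into a manifold with boundary $M$, the \emph{regular part} of $V$. Two sheets in (b) count as disjoint in $M$, even where their boundaries touch.
\end{defn}

\subsection{Main results}

Let $m_\theta=7$ if $|\theta-90^\circ|<4.580^\circ$, let $m_\theta=6$ if $4.580^\circ\leq|\theta-90^\circ|<16.664^\circ$, and let $m_\theta=5$ otherwise. These numbers come from the classification of stable capillary cones in \cite{WZ26}.

\begin{thm}\label{thm:1}
Assume (A1)--(A4). Then $\sing V$ is empty if $n-1<m_\theta$, and otherwise
\[
\dim_{\cH}(\sing V)\leq n-1-m_\theta\leq n-6.
\]
In particular, if $3\leq n\leq5$ then every point of $\overline\Omega$ is regular.
\end{thm}

The new content is the statement on $\partial\Omega$. The contact line is smooth off a small set, and the angle along it is the one predicted by Young. Our second result is global.

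\begin{thm}\label{thm:2}
Assume (A1)--(A4). Then every component of $M$ has non-empty boundary, and $V=|M|$. Moreover
\[
e_i\,dx\rightharpoonup c_0\,\cH^{n-1}\lfloor_M\quad\text{on }\overline\Omega,
\]
and $M\cap\Omega$ agrees with $\partial^*\{u_\infty=1\}\cap\Omega$ up to an $\cH^{n-1}$-null set.
\end{thm}

Thus no energy is lost to hidden or folded interfaces. No genericity or convexity of $\Omega$ is needed. Finally we determine where wetting can occur.

\begin{thm}\label{thm:3}
Assume (A1)--(A4).
\begin{enumerate}
\item The mean curvature $H_{\partial\Omega}$ vanishes at $\|V\|$ a.e.\ point of $\partial\Omega$.
\item If $\Omega$ is mean convex, or if $\cH^{n-1}(\{H_{\partial\Omega}=0\})=0$, then $\|V\|(\partial\Omega)=0$. In this case $u_i|_{\partial\Omega}$ converges in $L^1(\partial\Omega)$ to the trace of $u_\infty$, and
\[
E_{\eps_i}(u_i)\to c_0\,\cH^{n-1}(\partial^*\{u_\infty=1\}\cap\Omega)+\int_{\partial\Omega}\sigma(u_\infty)\,d\cH^{n-1}.
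\]
\end{enumerate}
\end{thm}

For equilibria of bounded index, the non-concentration hypothesis of \cite{MTTW24} therefore holds in all mean convex domains and in all real analytic ones. The analogue of part 1 for $\sigma=0$ is due to \cite{LPS26}.

\begin{rem}
The theorems cover the stable equilibria of the gradient flow, all local minimisers, and min-max solutions of bounded index, provided the energy is bounded. We do not treat moving interfaces, and we do not claim that $m_\theta$ is optimal. The regularity theorems that we import, including those of the preprint \cite{WZ26}, are stated in Appendix \ref{sec:cited}.
\end{rem}

There are two main obstacles. The first is that the interior theory rests on an $L^2$ bound for the diffuse second fundamental form \cite{T05}, and for general $\sigma$ this quantity may be of order $1/\eps$ at the contact line. We replace it by a uniform bound on its horizontal part, and by a family of approximate conservation laws which carry the contact angle from scale $\eps$ up to scale one. They show that each sheet separately obeys Young's law. Adjacent sheets have opposite orientations, so they cannot be parallel at the wall when $\theta\neq\pi/2$. This is the source of multiplicity one.

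The second obstacle is that nothing is known in advance about the size of the singular set on the wall. We choose a counterexample to $\eps$-regularity which has least density at infinity. Minimality forces its singular set to be small, and the sheeting theorem of \cite{WZ26} then applies to it. This takes the place of the induction on density in \cite{W14}.

Section \ref{sec:diffuse} contains the estimates for positive $\eps$. In Section \ref{sec:limit} we pass to the limit and study blow-ups. Theorems \ref{thm:1}--\ref{thm:3} are proved in Section \ref{sec:reg}.

\section{Boundary behaviour of stable solutions}\label{sec:diffuse}

We work with a class of sequences that is preserved by blowing up.

\begin{defn}
Let $O\subset\R^n$ be open and $p\in O$. A sequence $u_i$ is \emph{admissible} in $O$, with exceptional point $p$, if the following hold. Each $u_i$ solves \eqref{eq:AC} in a smooth bounded domain $\Omega_i$, with $|u_i|\leq1$ and $\eps_i\to0$. The $\Omega_i$ converge locally smoothly to a domain $\Omega_\infty$. The integrals of $e_i$ are bounded on compact subsets of $O$. Finally, in each open set $O'\Subset O\setminus\{p\}$, the solution $u_i$ is stable for all large $i$.
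\end{defn}

For every $x_0\in\overline\Omega$, the sequence in (A3) has a subsequence which is admissible in a ball about $x_0$, with $p=x_0$. Otherwise, for each $r$ there would be $\rho<r$ such that $u_i$ is unstable in $B_r(x_0)\setminus\overline{B_\rho(x_0)}$ for all large $i$. Arbitrarily many disjoint annuli of this kind contradict (A4).

For the rest of this section we fix an admissible sequence, drop the index $i$, and \emph{dilate space by the factor $1/\eps$}. Thus
\begin{equation}\label{eq:unit}
\Delta u=W'(u),\qquad u_t=\sigma'(u)\ \text{ on the wall},
\end{equation}
and $e$, $\xi$, $Q$ are given by their formulas with $\eps=1$. Integrals are taken over the dilate of a compact subset of $O\setminus\{p\}$, which lies near the wall whenever horizontal quantities appear. Constants may depend on this compact set, and $\eps$ is always small. We write $\int_\partial$ for integrals over the wall. A \emph{macroscopic cutoff} is a function $\varphi(\eps x)$ with $0\leq\varphi\in C_c^\infty(O\setminus\{p\})$. We write $o_K(1)$ for a quantity which tends to zero when first $\eps\to0$ and then $K\to\infty$.

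Unless $u\equiv\pm1$, a case we may ignore, we have $|u|<1$ up to the wall. The functions $1\pm u$ solve linear Robin problems with bounded coefficients. The Harnack inequality and Schauder estimates give
\begin{equation}\label{eq:harnack}
|\nabla u|+|\nabla^2u|\leq CR,\qquad R(u(x))\leq C(L)R(u(y))\ \text{ if }|x-y|\leq L.
\end{equation}
In particular $e$ is comparable to $R^2$.

The stress tensor $T=eI-\nabla u\otimes\nabla u$ is divergence free. Hence, as in \cite{KT18,MTTW24},
\begin{equation}\label{eq:stress}
\int T:\nabla X=\int_\partial X\cdot\nabla^\top\sigma(u)+(e-u_t^2)\,X\cdot\nu
\end{equation}
for compactly supported $X$. By (A2), $ce\leq e-u_t^2\leq e$ on the wall, with $c>0$. Let $\varphi$ be a macroscopic cutoff. Take $X=\varphi\nn$ and then $X=\varphi\min(t,\tau/\eps)\nn$, noting that $T(\nn,\nn)=|\nabla^\top u|^2-\xi$. Together with the energy bound this gives
\begin{equation}\label{eq:basic}
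\int e\leq C\eps^{-m},\qquad\int_\partial e\leq C\eps^{1-m},\qquad
\int_{\{t<\tau/\eps\}}|\nabla^\top u|^2\leq C\tau\eps^{-m}+C\int|\xi|.
\end{equation}

We use stability through a positive first eigenfunction $\psi$ of $Q$. It is taken on an open set where $u$ is stable, and these sets exhaust $O\setminus\{p\}$ as $i\to\infty$. The eigenvalue is non-negative and bounded. With $b=\nabla\log\psi$ we therefore have
\begin{equation}\label{eq:ground}
|b|\leq C,\qquad Q(f)\geq\int|\nabla f-fb|^2
\end{equation}
for compactly supported Lipschitz $f$.

\subsection{Stability inequalities}

Fix a Fermi chart. For $a\in\R^m$ put $u_a=a\cdot\nabla_{x'}u$ and $Y_a=\nabla u_a-u_ab$. Let $|Y'|^2=\sum_{j=1}^m|Y_j|^2$, the sum being over the coordinate directions. Let $\eta\leq C$ be such that the first and second derivatives of the metric are bounded by $\eta\eps$ and $\eta\eps^2$. If $\Omega_\infty=\HH$ we use charts converging to the identity, so that $\eta\to0$. The next lemma is a horizontal form of the Sternberg--Zumbrun inequality \cite{SZ98}; compare also \cite{FS25}.

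\begin{lem}\label{lem:horizontal}
We have $\int|Y'|^2\leq C\eps^{2-m}$. Moreover, for $|a|=1$ and every macroscopic cutoff $\zeta$,
\begin{equation}\label{eq:riccati}
\int_{\{u_a>0\}}\zeta^2|Y_a|^2+u_aY_a\cdot\nabla\zeta^2\leq C\eta\,\eps^{2-m}.
\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{eq:unit} gives $\partial_tu_a=\sigma''(u)u_a$ on the wall, and
\[
-\Delta u_a+W''(u)u_a=(\partial_ag^{jk})u_{jk}+O(\eta\eps^2|\nabla u|),
\]
where $j,k$ are horizontal. Since $Q(\zeta u_a^+)=\int(u_a^+)^2|\nabla\zeta|^2+Q(u_a,\zeta^2u_a^+)$, inequality \eqref{eq:ground} bounds the left side of \eqref{eq:riccati} by
\[
\int\zeta^2(\partial_ag^{jk})u_a^+u_{jk}+C\eta\eps^{2-m}.
\]
Now use
\[
2u_a^+u_{jk}=\partial_k(u_a^+u_j)+1_{\{u_a>0\}}(u_a\partial_ku_j-u_j\partial_ku_a),
\]
together with $u_a\nabla u_j-u_j\nabla u_a=u_aY_j-u_jY_a$. Integrating by parts in $x_k$ produces no wall term. So the left side of \eqref{eq:riccati} is at most
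\[
C\eta\eps^{2-m}+C\eta\eps\int\zeta^2|\nabla u||Y'|.
\]
Sum over the $2m$ signed coordinate directions and apply Young's inequality and \eqref{eq:basic}. This gives the first assertion, and the second then follows from the Cauchy--Schwarz inequality.
\end{proof}

Directly from the definition of $Y'$,
\begin{equation}\label{eq:omega}
|\nabla^\top u||\nabla\omega|+|\nabla^2u\,v|\leq C(|Y'|+\eps R)
\end{equation}
for every horizontal unit vector $v$ orthogonal to $\nabla u$.

Next we use all the Euclidean derivatives of $u$. Put $Y=\nabla^2u-\nabla u\otimes b$. Let $Z$ be the set of wall points at which $R\geq\delta_0$, where $\delta_0>0$ is fixed in the following lemma.

\begin{lem}\label{lem:full}
There are $\delta_0,L_0>0$ such that the following holds. Let $0\leq\zeta\leq1$ be Lipschitz with compact support, and put $I(\zeta)=\int e|\nabla\zeta|^2+\int_\partial e|\nabla^\top\zeta|^2$. Then:
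\begin{enumerate}
\item $\int\zeta^2|Y|^2\leq CI(\zeta)+C\int_\partial e\zeta^2$;
\item $\int_\partial e\zeta^2\leq CI(\zeta)$ if $\zeta=0$ on $Z$;
\item $\int\zeta^2\xi^2/R^2\leq CI(\zeta)+C\int_\partial e\zeta^2+C\int_{\{\dist(\cdot,\,\spt\zeta)<L_0\}}|Y|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Part 1.} Each Euclidean derivative $u_l$ solves the linearised equation in the interior. So $Q(u_l,f)=-\int_\partial f\mathsf B_l$, where $\mathsf B=\nabla^2u\,\nn-\sigma''(u)\nabla u$. By \eqref{eq:unit}, the horizontal part of $\mathsf B$ is $O(\eps R)$, and $\mathsf B\cdot\nn=W'-\sigma'\sigma''-\Delta^\top u+O(\eps R)$. Thus, for a smooth function $h=h(u)$ with $|h|\leq CR$,
\begin{equation}\label{eq:wallterm}
\int_\partial\zeta^2h\,\mathsf B\cdot\nn=\int_\partial\zeta^2\big[h(W'-\sigma'\sigma'')+h'|\nabla^\top u|^2\big]+O\Big(\int_\partial e(\eps\zeta^2+\zeta|\nabla^\top\zeta|)\Big).
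\end{equation}
We have
\[
\sum_lQ(\zeta u_l)=\int|\nabla u|^2|\nabla\zeta|^2-\int_\partial\zeta^2\,\nabla u\cdot\mathsf B.
\]
Part 1 follows from \eqref{eq:ground}, and from \eqref{eq:wallterm} with $h=\sigma'$.

\emph{Part 2.} On the wall outside $Z$, the function $u$ is close to one of the wells. There we write $v=u\mp1$, $k=W''(\pm1)^{1/2}$ and $s=\sigma''(\pm1)$. Then $|s|<k$ by (A2). Define
\[
z(x',t)=(k-s)\,\zeta(x',0)\,v(x',0)\,\chi(t),
\]
where $\chi$ has compact support, $\chi(0)=1$, and $\chi$ is close to $\exp(-kt)$ in $H^1(0,\infty)$. Note that $\int z^2+|\nabla z|^2\leq C\int_\partial e\zeta^2+CI(\zeta)$. We expand the inequality $0\leq\sum_lQ(\zeta u_l+z\nn_l)$ by means of
\[
Q(\zeta u_l,f)=Q(u_l,\zeta f)+\int\nabla\zeta\cdot(u_l\nabla f-f\nabla u_l).
\]
In what follows we omit errors bounded by $\tau\int_\partial e\zeta^2+C(\tau)I(\zeta)$. Here $\tau$ can be made as small as we like by choosing $\chi$, then $\delta_0$, then $\eps$. Indeed, by \eqref{eq:harnack}, $W''(u)$ is then close to $k^2$ on $\spt z$.

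By \eqref{eq:wallterm} with $h=\sigma'+2(k-s)v$, the terms containing $\mathsf B$ contribute
\[
-(2k-s)\int_\partial\zeta^2\big[(k^2-s^2)v^2+|\nabla^\top v|^2\big].
\]
The terms quadratic in $z$ contribute
\[
(k-s)^2\int_\partial\zeta^2\Big[(k+s)v^2+\frac{|\nabla^\top v|^2}{2k}\Big].
\]
(The constants are understood separately for the two wells.) The sum is at most $-k(k^2-s^2)\int_\partial\zeta^2v^2$. Since $v^2$ is comparable to $e$, this proves part 2.

\emph{Part 3.} The definition of $Y$ and the identity $\nabla\xi=\nabla^2u\,\nabla u-\Delta u\,\nabla u$ give
\begin{equation}\label{eq:Y}
|\nabla\xi|\leq CR|Y|,\qquad|\nabla u||\nabla N|\leq|Y|,\qquad W'(u)=b\cdot\nabla u+\tr Y.
\end{equation}
Choose $L_0$ so that the constant solution $\gamma$ is unstable in a ball of radius $L_0/4$. There is $\delta>0$ such that $\int_{B_{L_0}(x)}|Y|^2\geq\delta$ whenever $|u(x)-\gamma|\leq\delta$ and $|\nabla u(x)|\leq\delta$. If not, compactness gives a stable solution with $|\nabla^2u|\leq C|\nabla u|$ which has $u=\gamma$ and $\nabla u=0$ at the centre. It is then identically $\gamma$, a contradiction.

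Let $S=\{|\nabla u|<cR\}$ with $c$ small. Where $|u-\gamma|\geq\delta$ we have $R\leq C|W'(u)|$, so \eqref{eq:Y} gives $R\leq C|Y|$ at such points of $S$. By Fubini's theorem, $\int_S\zeta^2R^2$ is therefore bounded by the last term in part 3.

Put $\widetilde N=\nabla u/\max(|\nabla u|,cR)$. Then $|\nabla\widetilde N|\leq C(|Y|/R+1_S)$. Let $G(s)=\int_0^sR^{-3}$, so that $|G|\leq CR^{-2}$. Apply the divergence theorem to $\zeta^2\xi^2G(u)\widetilde N$. The term in which $G$ is differentiated is non-negative, and is at least $c\zeta^2\xi^2/R^2$ outside $S$. Since $|\xi|\leq CR^2$, we obtain
\[
\int_{S^c}\zeta^2\frac{\xi^2}{R^2}\leq C\int\zeta\frac{|\xi|}{R}\big(\zeta|Y|+\zeta R1_S+R|\nabla\zeta|\big)+C\int_\partial\zeta^2R^2.
\]
On $S$ we have $\xi^2/R^2\leq CR^2$. Young's inequality completes the proof.
\end{proof}

Put $\cD=|Y|^2+\xi^2/R^2$. Parts 1 and 3 with macroscopic cutoffs give
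\begin{equation}\label{eq:D}
\int\cD\leq C\eps^{1-m},\qquad\int|\xi|\leq C\eps^{1/2}\eps^{-m}.
\end{equation}

\subsection{Contact layers}

A \emph{contact layer} is a stable solution $U(x_1,t)$ of \eqref{eq:unit} on a half-plane with $|U|<1$ and $U_1>0$. We also regard it, after any horizontal rigid motion, as a function on $\HH$.

\begin{lem}\label{lem:layer}
The only stable solutions $U(t)$ of \eqref{eq:unit} with $|U|\leq1$ are $\pm1$. The contact layers with $U(0,0)=0$ form a compact set in $C^2_{\rm loc}$. Moreover:
\begin{enumerate}
\item $U\to\pm1$ as $x_1\to\pm\infty$, and $\int_\R U_1U_t\,dx_1=c_0\cos\theta$ for every $t\geq0$;
\item for each $\delta>0$, we have $\nabla U/R(U)\to(\sin\theta,\cos\theta)$ on $\{R(U)\geq\delta\}$ as $t\to\infty$, uniformly in $U$;
\item the energy of $U$ in a half-disc of radius $K$ is $o(K^2)$, uniformly in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
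A bounded solution of one variable has constant discrepancy $\xi\leq0$. If $\xi<0$, it is periodic or equal to $\gamma$, and so it is unstable on a half-line. If $\xi=0$, the boundary condition reads $|\sigma'(U(0))|=R(U(0))$, and (A2) forces $U\equiv\pm1$.

A limit of normalised contact layers has $U_1>0$ or $U_1\equiv0$, by the maximum principle. The second case has just been excluded, which proves compactness.

The limits of $U$ as $x_1\to\pm\infty$ are stable solutions of one variable, so they are $\pm1$. The equation $\partial_t(U_1U_t)=\partial_1T_{11}$ shows that the integral in part 1 is independent of $t$; this is a Hamiltonian identity in the sense of \cite{Gui08}. At $t=0$ the integral equals $\sigma(1)-\sigma(-1)$.

For part 2, take any sequence of layers and any heights $t_j\to\infty$. Parametrise the line $\{t=t_j\}$ by $s=U\in(-1,1)$, so that
\[
\int_{-1}^1U_t\,ds=c_0\cos\theta.
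\]
Bounded stable solutions on $\R^2$ are one-dimensional \cite{GG98,AC00}. Hence every limit of translates centred in $\{R(U)\geq\delta,\ t=t_j\}$ is a heteroclinic with $\nabla U=R(U)N$, for a constant unit vector $N$. Suppose that every such limit, for every $\delta$, has $N_1=0$. Then, along a subsequence, $U_t\to\pm R(s)$, with a sign independent of $s$ by continuity. This gives $\cos\theta=\pm1$, which is false. So some limit has $N_1>0$. That limit accounts for all levels $s$ on the line, and the identity gives $N=(\sin\theta,\cos\theta)$. This proves part 2.

By part 2, the set $\{R(U)\geq\delta\}$ meets each high horizontal line in a set of length at most $C/\delta$. So the energy in part 3 is at most $C\delta^2K^2+C(\delta)K$.
\end{proof}

Given $L$ and $\tau$, we call a wall point $y$ \emph{good} if $u$ is within $\tau$ in $C^2(B_L(y))$ of $\pm1$ or of a contact layer, in Fermi coordinates orthonormal at $y$. Other wall points are \emph{bad}. We write $d_Z=\dist(\cdot,Z)$.

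\begin{lem}\label{lem:good}
\begin{enumerate}
\item For fixed $L$ and $\tau$, the bad points are covered by $O(\eps^{2-m})$ unit balls.
\item For fixed $K\geq1$ and small $\eps$, the set $Z$ is covered by $CK^{1-m}\eps^{1-m}$ balls of radius $K$, where $C$ is independent of $K$.
\item $\int_{\{d_Z>K\}}\cD+\int_{\partial\cap\{d_Z>K\}}e=o_K(1)\,\eps^{1-m}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $L',c>0$ such that $\int_{B_{L'}(y)}|Y'|^2\geq c$ at every bad point $y$. Otherwise, translates about bad points converge to a stable solution on $\HH$ with $|\nabla u_a|\leq C|u_a|$ for all $a\in\R^m$. A horizontal derivative of this solution which vanishes at one point vanishes identically. So the solution is $\pm1$ or a contact layer, a contradiction. Part 1 now follows from Lemma \ref{lem:horizontal}.

Take $L=10K$ and $\tau$ small, and let $\{y_j\}$ be a maximal $K$-separated subset of $Z$. If $y_j$ is good, then $u$ is nearly independent of $m-1$ horizontal variables near $y_j$. Hence the wall integral of $e$ over $B_{K/2}(y_j)$ is at least $cK^{m-1}$. Part 2 follows from \eqref{eq:basic} and part 1.

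By Lemma \ref{lem:layer}, the energy in $B_{3K}(y_j)$ is $o(K^{m+1})$ for good $y_j$. Therefore
\[
K^{-2}\int_{\{d_Z<2K\}}e=o_K(1)\,\eps^{1-m}.
\]
Let $\zeta$ be a macroscopic cutoff multiplied by $\min((d_Z/K-1)^+,1)$. Then $I(\zeta)=o_K(1)\eps^{1-m}$. Apply parts 2, 1 and 3 of Lemma \ref{lem:full}, in that order, to three such functions, each equal to $1$ on the $L_0$-neighbourhood of the support of the next. This proves part 3.
\end{proof}

The next lemma reduces integrals along the wall to integrals across one layer.

\begin{lem}\label{lem:local}
Fix $K$. For $y$ on the wall, let $F(y)$ be a continuous function of $\eps y$, of $\nn$, and of the values of $(u,\nabla u)$ at $y$ and at $y+K\nn$. Suppose that it has compact support in the first variable, and that
\[
|F(y)|\leq C(R|\nabla^\top u|)(y)+C(R|\nabla^\top u|)(y+K\nn).
\]
Suppose also that $|\int_\R F\,dx_1|\leq\delta$ whenever $\eps y$ and $\nn$ are frozen and $u$ is replaced by a contact layer. Then
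\[
\limsup_{\eps\to0}\eps^{m-1}\Big|\int_\partial F\Big|\leq C\delta,
\]
with $C$ independent of $K$ and $\delta$.
\end{lem}

\begin{proof}
By a partition of unity we may work in one nearly isometric chart. Replace $F$ by its mollification $F_L$ at a large scale $L$. By \eqref{eq:harnack}, $|F|\leq C(K)e$ on the wall. So by Lemma \ref{lem:good} the region $\{d_Z>3L\}$ contributes $C(K)o_L(1)\eps^{1-m}$. The remaining region has area at most $CL\eps^{1-m}$.

Define good points using the radius $10L$ and a tolerance $\tau$. The bad points contribute $O(\eps^{2-m})$. At a good point of the remaining region, up to an error which vanishes with $\tau$ and $\eps$,
\[
F_L=\frac1L\int_\R\rho(x_1/L)F\,dx_1.
\]
Here $\rho$ is a marginal of the mollifier, and the integral is evaluated on a contact layer. By monotonicity and compactness of the layers, $\int|F|\,dx_1$ has uniformly small tails about the zero of $U(\cdot,0)$. Hence the expression above is at most $(C\delta+o_L(1))/L$ in absolute value. Let $\eps\to0$, then $\tau\to0$, then $L\to\infty$.
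\end{proof}

\subsection{Conservation laws}

Let $f\in C_c^\infty(0,\pi)$. Let $\varphi=\varphi(\eps x,\omega)$ be smooth, with compact support in $O\setminus\{p\}$ in the first variable. Let $\chi\in C_c^\infty(\frac12,2)$ equal $1$ near $1$. Put $\dot N=\partial_\beta N=\cos\beta\,\omega-\sin\beta\,\nn$. We define vector fields $X$, $J$ and a $1$-form $\alpha$ by
\[
X=\varphi\,\chi\Big(\frac{|\nabla u|}{R}\Big)\big(f'(\beta)N-f(\beta)\dot N\big),\qquad J=TX,\qquad
\alpha=(J\cdot\nn)\,\omega^\flat-(J\cdot\omega)\,dt.
\]
They are smooth, and $R\leq C|\nabla^\top u|$ on their supports. Since $TN=-\xi N$ and $T\dot N=e\dot N$,
\begin{equation}\label{eq:flux}
J\cdot\nn=\varphi f(\beta)R|\nabla^\top u|+O(|\xi|).
\end{equation}
We also put $\alpha_0=u_t\,du-\xi\,dt$. Observe that $\alpha=\alpha_0$ on any open set where $\varphi=\chi=1$, $f=\cos\beta$ and $f'=-\sin\beta$, since there $X=-\omega$.

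\begin{lem}\label{lem:conserve}
Let $\cE=\cD+|\nabla^\top u|(|Y'|+\eps R)$. Then
\[
|\dv J|+|d\alpha|+|d\alpha_0|\leq C\cE,\qquad
\int_{\{K<t<2\tau/\eps\}}\cE\leq\big(C\tau^{1/2}+o_K(1)\big)\eps^{1-m}.
\]
\end{lem}

\begin{proof}
We have $\dv J=T:\nabla X$. The field $X$ was chosen so that
\[
\partial_\beta(f'N-f\dot N)=(f''+f)N.
\]
Since $TN=-\xi N$, the terms containing $\nabla\beta$ are bounded by $C|\xi||\nabla\beta|$. By \eqref{eq:Y} this is at most $C|\xi|(|Y|/R+\eps)$, and hence at most $C\cE$ on $\spt X$. The term containing $\chi'$ is at most $CR^2$ by \eqref{eq:harnack}. It is supported where $|\xi|\geq cR^2$, so it is at most $C\cD$. The remaining terms are at most $CR^2(|\nabla\omega|+\eps)$, and \eqref{eq:omega} bounds them by $C\cE$.

Let $v$ be a horizontal unit vector orthogonal to $\omega$. Then $\partial_vu=0$, so \eqref{eq:omega} shows that the derivatives of $J\cdot\nn$ and $J\cdot\omega$ along $v$ are $O(\cE)$. It follows that $d\alpha=(\dv J)\,dt\wedge\omega^\flat+O(\cE)$.

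In Fermi coordinates, using \eqref{eq:unit}, the components of $d\alpha_0$ are
\[
u_{tj}u_k-u_{tk}u_j\qquad\text{and}\qquad g^{kl}(u_ku_{lj}-u_ju_{kl})+O(\eps R|\nabla^\top u|).
\]
Both are $O(\cE)$, because $u_j\nabla u_k-u_k\nabla u_j=u_jY_k-u_kY_j$.

Finally, $t\leq d_Z$, so Lemma \ref{lem:good} controls the integral of $\cD$. The rest of $\cE$ is handled by the Cauchy--Schwarz inequality, \eqref{eq:basic}, \eqref{eq:D} and Lemma \ref{lem:horizontal}.
\end{proof}

\section{Boundary behaviour of the limit}\label{sec:limit}

We now undo the dilation.

\subsection{Young's law as a trace}

Consider an admissible sequence. After passing to a subsequence we have limits $V$ and $u_\infty$, and Theorem \ref{thm:A} applies to them inside $\Omega_\infty$. Let $s\geq0$ be the weak-$*$ limit of $\sigma(u_i)/c_0$ on the wall, and put $\overline V=V+s|\partial\Omega_\infty|$. By \eqref{eq:basic} we may also define, away from $p$, the \emph{contact measure}
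\[
\Gamma(\varphi)=\lim_{i\to\infty}\frac1{c_0}\int_{\partial\Omega_i}\varphi(x,\omega)\,R(u_i)|\nabla^\top u_i|\,d\cH^m.
\]

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item We have $\xi_i\to0$ in $L^1_{\rm loc}(O)$ and $e_i\,dx\rightharpoonup c_0\|V\|$. The varifold $\overline V$ is stationary for tangential fields, and locally $\|\overline V\|(B_r(x))\leq Cr^m$.
\item The restriction of $V$ to the wall is $\lambda|\partial\Omega_\infty|$, where $\lambda\geq0$ is locally bounded.
\item There is a measure $P$ on the wall such that, for $X\in C^1_c(O\setminus\{p\};\R^n)$,
\begin{equation}\label{eq:firstvar}
\delta V(X)=\cos\theta\int X\cdot\omega\,d\Gamma+\int X\cdot\nu\,dP.
\end{equation}
If $\Gamma$ vanishes over an open set, then so does $P$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:D}, $\xi_i\to0$ away from $p$. For tangential $X$, integrate the wall term in \eqref{eq:stress} by parts and pass to the limit in all of $O$. Test the result with the position field about $p$ (in Fermi coordinates if $p$ is on the wall), cut off at a radius tending to zero. This shows that the limit of $\tr T$ has no atom at $p$. Since $\tr T\geq(n-2)e$, neither has the limit of the energy. The convergence and stationarity in part 1 follow. The mass bound follows from the monotonicity formula at a free boundary \cite{GJ86,KT17}.

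By \eqref{eq:basic} we have $\int_{\{t<\tau\}}\sin^2\beta\,dV\leq C\tau$, locally away from $p$. Together with the mass bound this gives part 2.

By \eqref{eq:basic}, $W(u_i)\to0$ in $L^1_{\rm loc}$ on the wall. Hence $\sigma(u_i)-\cos\theta\,\Phi(u_i)$ converges there to the constant $\sigma(-1)$. So \eqref{eq:stress} gives \eqref{eq:firstvar}, with $c_0P$ at most the limit of the wall measures $e_i\,d\cH^m$.

Suppose that $\Gamma$ vanishes over an open set, and return for a moment to the dilated variables. By compactness of the contact layers, each good point of $Z$ contributes a fixed amount to $\int_\partial R|\nabla^\top u|$ in the unit ball around it. Over a compact subset, $Z$ is therefore covered by $o(\eps^{1-m})$ unit balls. Part 3 of Lemma \ref{lem:good} now gives $\int_\partial e=o(\eps^{1-m})$ there. Hence $P=0$.
\end{proof}

Because of the mass bound, the stationarity identities below extend across $p$, and across any closed $\cH^{m-1}$-null set, by the usual cutoff argument. We shall use this without comment.

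\begin{prop}\label{prop:young}
For every $f\in C_c^\infty(0,\pi)$ and every smooth $\varphi(x,\omega)$ with compact support in $x\in O\setminus\{p\}$,
\[
\lim_{\tau\to0}\frac1\tau\int_{\{\tau<t<2\tau\}}\varphi(x,\omega)f(\beta)\sin\beta\,dV=f(\theta)\,\Gamma(\varphi).
\]
\end{prop}

\begin{proof}
Work in the dilated variables. The divergence theorem and Lemma \ref{lem:conserve} give
\[
\Big|\frac{\eps^m}{\tau}\int_{\{\tau/\eps<t<2\tau/\eps\}}J\cdot\nn-\eps^{m-1}\int_{\{t=K\}}J\cdot\nn\Big|\leq C\tau^{1/2}+o_K(1).
\]
By \eqref{eq:flux} and \eqref{eq:D}, the first term converges as $\eps\to0$ to $c_0$ times the average in the statement. For the second term put
\[
F(y)=(J\cdot\nn)(y+K\nn)-f(\theta)\big(\varphi R|\nabla^\top u|\big)(y).
\]
On a contact layer, parametrise both horizontal lines by the value $s$ of $U$. The quotient $(J\cdot\nn)/U_1$ is bounded by $CR(s)$. By Lemma \ref{lem:layer} it converges to $\varphi f(\theta)R(s)$ as $K\to\infty$. Hence $\int F\,dx_1\to0$, uniformly over all layers. By Lemma \ref{lem:local}, the second term is $c_0f(\theta)\Gamma(\varphi)+o_K(1)$.
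\end{proof}

\subsection{Blow-ups}

If $O=\R^n$ and $\Omega_\infty=\HH$, the mass ratios of $\overline V$ about any wall point $x$ are non-decreasing. We denote their limits at zero and at infinity by $\Theta(V,x)$ and $\Theta_\infty(V)$. The second is independent of $x$. If the two are equal, then $V\lfloor_\HH$ is a cone with vertex $x$.

Let $\cC$ be the set of all such limits with $\Theta_\infty\leq\Lambda$, where $\Lambda$ bounds the mass ratios of the limit of the sequence in (A3). (The functions $s$ and $u_\infty$ are understood to accompany $V$.) By a diagonal argument $\cC$ is compact. It is invariant under dilations and horizontal rigid motions, and $\Theta_\infty$ is lower semicontinuous on it.

By a \emph{sequence of rescalings} we mean either a sequence in $\cC$, or a sequence obtained from the original limit in $\Omega$ by rescaling about wall points, at radii tending to zero, and rotating the inward normal to $e_n$. In both cases a subsequence converges to an element of $\cC$, again by a diagonal argument.

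We write $A$ for the second fundamental form of the regular part. We call $V\in\cC$ \emph{flat} if $A=0$ in $\HH$.

\begin{prop}\label{prop:flat}
Let $V\in\cC$ be flat. Then one of the following holds.
\begin{enumerate}
\item $\spt V\cap\HH$ consists of at most $\Lambda$ horizontal hyperplanes, possibly none.
\item $V$ consists of one or two half-hyperplanes of multiplicity one on which $\beta=\theta$, and $\|V\|(\partial\HH)=0$. If there are two, they are disjoint in $\HH$ and have opposite directions $\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm:A} and the mass bound, $\spt V\cap\HH$ is a finite disjoint union of sets of the form $\Pi\cap\HH$, with $\Pi$ a hyperplane. Suppose that one of them is not horizontal. Then none is, and their boundaries are parallel.

On such a half-hyperplane, let $k^\pm$ be the weights that $V$ gives to the two orientations. By Proposition \ref{prop:young}, an orientation of positive weight has $\beta=\theta$. Since $\theta\neq\pi-\theta$, one of the weights vanishes. On the other hand, passing to the limit in $\nabla\Phi(u_i)$ shows that
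\[
(k^+-k^-)N\,\cH^m=D1_{\{u_\infty=1\}}
\]
along the half-hyperplane. So the other weight is $1$. It follows that $\omega$ changes sign from one half-hyperplane to the next, and that their slopes alternate between $\pm\cot\theta$. Three of them could not be disjoint.

It remains to show that $\lambda=0$. Proposition \ref{prop:young} identifies $\Gamma$ with the sum of the measures $\cH^{m-1}\otimes\delta_\omega$ on the edges. So \eqref{eq:firstvar} shows that $\lambda|\partial\HH|$ is stationary for tangential fields, and $\lambda$ is constant. Pass to a tangent cone and move along its edge. We may then assume that the edges are $\{x_1=t=0\}$, that one half-hyperplane has $\omega=e_1$, and that $p$ is far from the origin. We shall show that a layer along the wall would have to cross this half-hyperplane.

We use two forms from Lemma \ref{lem:conserve}, pulled back to the undilated variables. Let $\alpha_2=\alpha_0-\alpha$, where $\alpha$ has $\varphi=1$ near the unit cube and $f=\cos\beta$ near $\theta$. Let $\alpha_1$ be another form of type $\alpha$, with $f(\theta)=1$, and with $\varphi=1$ near $\omega=e_1$ and $\varphi=0$ near $\omega=-e_1$. We take its functions $f$ and $\chi$ to have such small supports that $\alpha_1$ and $\alpha_2$ have disjoint supports.

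Let $\delta>0$. Choose $K$ large and $\tau$ small. Consider the box
\[
\mathcal B=\{x'\in(-1,1)^m,\ K\eps_i<t<\tau_i\},
\]
where $\tau_i\in(\tau,2\tau)$ is chosen by averaging. For large $i$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\int_{\mathcal B}|d\alpha_1|+|d\alpha_2|\leq\delta$. This is Lemma \ref{lem:conserve}.
\item The horizontal part of $\alpha_2$ has $L^1$ norm at most $\delta$ on the top and bottom faces. On the top this holds because $\xi_i\to0$ and $\beta=\theta$ for $V$ in $\HH$. On the bottom it follows from Lemma \ref{lem:local} and part 2 of Lemma \ref{lem:layer}.
\item $\int_{\mathcal B\cap\{|x_1|>1/2\}}|\alpha_1|\leq\delta$, because $|\alpha_1|\leq C\eps_i|\nabla^\top u_i|^2$.
\item As a function of $(x_2,\dots,x_m)$, the integral $\int\alpha_1(\partial_1)\,dx_1$ along the top face is within $\delta$ of $c_0$ in $L^1$. Indeed, on $\{\tau<t<2\tau\}$ we have $\alpha_1(\partial_1)-\vartheta\,\partial_1\Phi(u_i)\to0$ in $L^1$, where $\vartheta$ is a cutoff around the half-hyperplane with $\omega=e_1$.
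\item As a function of $x'$, the vertical integral $\int\alpha_2(\partial_t)\,dt$ is within $C\delta$ of $c_0\lambda$ in $L^1$. Indeed, its total variation is at most $C\delta$ by (i) and (ii). Its mean over $\{x_1<-1/2\}$ tends to $c_0\lambda$, because $\alpha_2(\partial_t)=e_i+O(\eps_i|\nabla^\top u_i|^2)$, and the energy in $\{t<K\eps_i\}$ tends to zero by \eqref{eq:harnack} and \eqref{eq:basic}.
\end{enumerate}
By Chebyshev's inequality we can fix $x_2,\dots,x_m$ and $\ell\in(\frac12,1)$ so that, on the rectangle $\{|x_1|\leq\ell,\ K\eps_i\leq t\leq\tau_i\}$, the following hold up to errors $C\delta$ in $L^1$. Both forms are closed. The form $\alpha_1$ vanishes on the two sides, and its integral along the top is $c_0$. The form $\alpha_2$ vanishes along the top and bottom, and its integral along the left side is $c_0\lambda$.

The supports of the two forms are disjoint compact subsets of the rectangle. So there is either a simple polygonal path from the left side to the right which misses $\spt\alpha_1$, or one from the bottom to the top which misses $\spt\alpha_2$. (Colour a fine hexagonal tiling according to whether a tile meets $\spt\alpha_1$.) Stokes' theorem gives $c_0\leq C\delta$ in the first case and $c_0\lambda\leq C\delta$ in the second. Since $\delta$ is arbitrary, $\lambda=0$.
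\end{proof}

Let $V\in\cC$. By the maximum principle, a component of its regular part either lies in the wall or meets the wall only along its own boundary. A component with non-empty boundary has multiplicity one, by Definition \ref{def:reg} and the constancy of the multiplicity. Let $\mu$ be its outward conormal. For horizontal $a$, the function $N_a=N\cdot a$ satisfies
\begin{equation}\label{eq:jacobi}
(\Delta+|A|^2)N_a=0,\qquad\partial_\mu N_a=qN_a,\quad\text{where }q=-\cot\theta\,A(\mu,\mu).
\end{equation}
Here $A(v,w)=-D_vN\cdot w$. The boundary condition holds because $\mu$ is a principal direction.

\begin{prop}\label{prop:stable}
Let $V\in\cC$.
\begin{enumerate}
\item The integral $\int_{\HH\cap B_r}|A|^2\,d\|V\|$ is finite for every $r$. At $\cH^{m-2}$ a.e.\ point of the wall, every tangent cone of $V$ is flat.
\item Every component $\Sigma$ of the regular part which meets $\HH$ satisfies
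\begin{equation}\label{eq:stability}
\int_\Sigma|A|^2f^2+\int_{\partial\Sigma}qf^2\leq\int_\Sigma|\nabla f|^2\qquad\text{for all }f\in C_c^1(\Sigma).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:horizontal}, the fields $Y_a/|\nabla u_i|$, now formed in the undilated variables, are locally bounded in $L^2(V_i)$ away from $p$. Along a subsequence they converge to fields $y_a\in L^2_{\rm loc}(V)$, linear in $a$, in the sense of measure-function pairs \cite{H86}. As $\eta\to0$, lower semicontinuity in \eqref{eq:riccati} gives
\begin{equation}\label{eq:riccatilimit}
\int_{\{N_a>0\}}\phi|y_a|^2+N_a\,y_a\cdot\nabla\phi\,dV\leq0.
\end{equation}
This holds for $\phi=\zeta^2$, and then by approximation for all non-negative $\phi\in C_c^\infty(\R^n\setminus\{p\})$.

The $l$-th component of $u_jY_k-u_kY_j$ is $\partial_k(u_ju_l)-\partial_j(u_ku_l)$, and $\eps u_ju_l\,dx\rightharpoonup c_0N_jN_l\|V\|$. On the regular part, the field $N_je_k-N_ke_j$ is tangent and divergence free. Integrating by parts there, we find that in $\HH$
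\begin{equation}\label{eq:identify}
N_jy_k-N_ky_j=N_j\nabla N_k-N_k\nabla N_j\qquad(1\leq j,k\leq m),
\end{equation}
where the left side is averaged over the two orientations according to $V$. Hence $\sin^2\beta\,|\nabla\omega|^2$ is at most the average of $\sum_j|y_j|^2$.

Let $v_1,\dots,v_{m-1}$ be an orthonormal basis of the horizontal tangent vectors. As $A$ is trace free,
\begin{equation}\label{eq:schoen}
\sin^2\beta\,|\nabla\omega|^2=\sum_{l=1}^{m-1}|Av_l|^2\geq\frac{|A|^2}{m+1}.
\end{equation}
Also $A=0$ a.e.\ on $\{\sin\beta=0\}$. Summing \eqref{eq:riccatilimit} over the signed coordinate directions now gives
\[
\int_\HH|A|^2\zeta^2\,d\|V\|\leq C\int|\nabla\zeta|^2\,d\|V\|.
\]
Since $m\geq2$, a logarithmic cutoff removes the restriction at $p$. The measure $|A|^2\|V\|\lfloor_\HH$ is thus locally finite and gives no mass to the wall. So its $(m-2)$-dimensional density vanishes at $\cH^{m-2}$ a.e.\ wall point \cite[\S3]{S83}. At such a point all tangent cones are flat, by the smooth convergence in Theorem \ref{thm:A}. This proves part 1.

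If $\partial\Sigma=\emptyset$, part 2 is contained in Theorem \ref{thm:A}. Otherwise $\Sigma$ carries a single orientation. By \eqref{eq:identify} there is a tangent field $\mathbf b$ on $\Sigma\cap\{\sin\beta>0\}$ such that, for every $a$, the tangential part of $y_a$ is $\nabla N_a-N_a\mathbf b$.

Fix $x\neq p$ in this set and take $a=\omega(x)$. Near $x$ we have $N_a>0$ on our sheet. If a second sheet passes through $x$, then $N_a<0$ on it, by Proposition \ref{prop:flat} applied to the tangent cone. So \eqref{eq:riccatilimit} involves only our sheet. Insert $\phi=F/N_a^2$, extended with zero normal derivative, where $F\geq0$ is supported near $x$. Using \eqref{eq:jacobi} we obtain
\[
\int_\Sigma|A|^2F+\int_{\partial\Sigma}qF=\int_\Sigma\nabla N_a\cdot\nabla\frac{F}{N_a}\leq\int_\Sigma\mathbf b\cdot\nabla F-|\mathbf b|^2F.
\]
The outer terms are linear in $F$ and do not involve $a$. By a partition of unity we may take $F=f^2$, and the last integrand is then at most $|\nabla f|^2$. This proves \eqref{eq:stability} when $f$ vanishes near $p$ and near $\{\sin\beta=0\}$. The latter is the critical set of the non-constant harmonic function $t$ on $\Sigma$. It is an analytic set of codimension at least two, disjoint from $\partial\Sigma$. It therefore has zero capacity, as does $\{p\}$, and \eqref{eq:stability} follows.
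\end{proof}

\begin{prop}\label{prop:class}
Let $V\in\cC$ satisfy $\cH^{m-2}(\sing V)=0$.
\begin{enumerate}
\item If a component $\Sigma$ of the regular part satisfies $\liminf_{r\to\infty}r^{-m}\int_{\Sigma\cap B_r}\sin^2\beta=0$, then it lies in a horizontal hyperplane.
\item Either $V$ is flat, or the union of the components which meet $\HH$ satisfies the hypotheses of Theorem \ref{thm:C}.
\end{enumerate}
\end{prop}

\begin{proof}
For part 1 we follow the De Giorgi iteration of Bellettini \cite{B25}, with the auxiliary function $h$ used in \cite{WZ26}. We may suppose that $\Sigma$ meets $\HH$. Put $g=\sin\beta$. Put $h=1-\cos\theta\cos\beta$ if $\partial\Sigma\neq\emptyset$, and $h=1$ otherwise. Both $g$ and $h$ satisfy the boundary condition in \eqref{eq:jacobi}. Moreover $(\Delta+|A|^2)h=|A|^2$, while by \eqref{eq:schoen}
\[
(\Delta+|A|^2)g=g|\nabla\omega|^2\geq\frac{|A|^2}{m+1}\quad\text{on }\{g>0\}.
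\]
For $0<\ell\leq1/(2m+2)$ let $f_\ell=(g-\ell h)^+$. Testing \eqref{eq:stability} with $f_\ell\zeta$ gives $\int f_\ell|A|^2\zeta^2\leq C\int f_\ell^2|\nabla\zeta|^2$. As $\cH^{m-2}(\sing V)=0$, this holds for all $\zeta\in C_c^1(\R^n)$. Consequently, for $\ell<\ell'\leq1/(2m+2)$,
\[
\int_\Sigma|\nabla f_{\ell'}|^2\zeta^2\leq\frac{C}{\ell'-\ell}\int_\Sigma f_\ell^2|\nabla\zeta|^2.
\]
The Michael--Simon inequality holds on $\Sigma$ without a boundary term, because
\[
\sin\theta\int_{\partial\Sigma}|f|=-\int_\Sigma\nabla|f|\cdot\nabla t\leq\int_\Sigma|\nabla f|.
\]
De Giorgi's iteration between the levels $\ell/2$ and $\ell$ now shows that $g\leq\ell h$ on $B_{r/2}$, provided that $r^{-m}\int_{\Sigma\cap B_r}g^2$ is small in terms of $\ell$. Let $r\to\infty$ along a suitable sequence, and then let $\ell\to0$. We obtain $g\equiv0$.

For part 2, suppose that a component meeting $\HH$ has no boundary. It is stationary in $\R^n$. Its tangent cones at infinity are stationary cones in a half-space, so they lie in the wall \cite[\S36]{S83}. By part 1 its closure is a horizontal hyperplane. A component with boundary would lie in the slab below this hyperplane. Its blow-downs would lie in the wall, where elements of $\cC$ have $\sin\beta=0$, so it would be horizontal by part 1. This is impossible. Hence no component has boundary, and $V$ is flat.

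In the remaining case every component meeting $\HH$ has multiplicity one, and together these components bound $\{u_\infty=1\}$ in $\HH$. Let $S$ be the trace of this set on the wall. Young's law and the divergence theorem give the stationarity required in Theorem \ref{thm:C}. Stability is Proposition \ref{prop:stable}. The condition on touching sheets follows from Proposition \ref{prop:flat}.
\end{proof}

\section{Boundary regularity}\label{sec:reg}

In this section $V$ is either the original limit in $\Omega$ or an element of $\cC$. At points of $\spt V$ off the wall we put
\[
\kappa=t\,|A|,
\]
with $\kappa=\infty$ at singular points. This quantity is scale invariant. By Theorem \ref{thm:A}, a lower bound for $\kappa$ at a point off the wall passes to limits, and so does an upper bound on an open set.

\subsection{Regularity under a curvature bound}

\begin{prop}\label{prop:small}
There is $\delta_1>0$ such that, if $\kappa\leq\delta_1$ in a neighbourhood of a wall point $x_0$, then $x_0$ is regular.
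\end{prop}

\begin{proof}
Fix $L$ large and then $\tau$ small. By compactness and Theorem \ref{thm:A}, we can choose $\delta_1$ so that the following holds at all wall points near $x_0$ and at all small scales. The rescaled varifold is $\tau$-close in $B_L$ to a flat element of $\cC$, which we call its \emph{model}. Moreover, in $B_L\cap\{t>1/L\}$ it consists of graphs over the model with $C^1$ norm at most $\tau$.

By Proposition \ref{prop:flat}, each point of $\spt V$ near $x_0$ and off the wall is then of one of two kinds. It is \emph{steep} if it has multiplicity one and $|\beta-\theta|\leq C\tau$. It is \emph{shallow} if $\sin\beta\leq C\tau$. The kind is locally constant. Following the gradient flow of $t$ on $\spt V$ from a steep point, we reach a steep point at any greater small height $h$, after travelling a distance at most $Ch$. By Propositions \ref{prop:limit} and \ref{prop:young},
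\begin{equation}\label{eq:nosteep}
V\text{ is stationary in every open set near $x_0$ without steep points.}
\end{equation}

\medskip\noindent\emph{Case 1: there are no steep points near $x_0$.} Using a model, choose a Fermi cylinder $D\times[0,h_0]$ about $x_0$ whose top misses $\spt V$. For $x'\in D$, list the heights of the points of $\spt V\cap\{t>0\}$ over $x'$, with multiplicity, as $h_1\geq h_2\geq\cdots$. Complete the list with zeros if it is finite. Each $h_j$ is Lipschitz on $D$, and it solves the minimal surface equation on $\{h_j>0\}$.

Let $\mathsf F(x',h,\nabla h)$ be the area integrand, and let $\mathsf F_h$ and $\mathsf F_{\nabla h}$ be its partial derivatives. Consider the distributions
\[
\pi_j(\phi)=\int_{\{h_j>0\}}\mathsf F_{\nabla h}\cdot\nabla\phi+\mathsf F_h\,\phi\,dx'.
\]
For $\phi\geq0$, test the equation with $\phi\min((h_j/\rho-1)^+,1)$ and let $\rho\to0$. Since $\mathsf F_{\nabla h}\cdot\nabla h_j\geq0$, this gives $\pi_j\leq0$. On the other hand, \eqref{eq:nosteep} applied to $\phi(x')\partial_t$ gives
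\[
\sum_j\pi_j=-\lambda\,\mathsf F_h(x',0,0)\,dx'.
\]
So each $\pi_j$ is a bounded function, and $h_j\in W^{2,r}_{\rm loc}(D)$ for all $r<\infty$. The first and second derivatives of $h_j$ vanish a.e.\ on $\{h_j=0\}$. Hence $\pi_j=0$. Now $\mathsf F_h(x',0,0)$ is a non-zero multiple of the mean curvature $H$ of the wall. We conclude that $\lambda H=0$ a.e.

The whole graph of $h_j$ is stationary for tangential fields, and so is the wall. For such fields, the part of the graph above the wall therefore has the same first variation as the region $\{h_j>0\}$ of the wall. Summing over $j$ and using the constancy theorem, we see that
\[
\lambda+\#\{j:h_j>0\}
\]
is a.e.\ constant on $D$. Thus only finitely many $h_j$ are not identically zero, and for each of them $\lambda\geq1$ a.e.\ on $\{h_j=0\}$. As $\lambda H=0$, these $h_j$ solve the minimal surface equation on all of $D$, and they are smooth.

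Those which vanish at $x_0$ coincide, by the strong maximum principle. Near $x_0$, the varifold $V$ is a multiple of this one graph plus a constant multiple of the wall. If the second multiple is positive, then the wall is minimal near $x_0$, and the graph coincides with it there. So either $V=0$ near $x_0$ or case (a) of Definition \ref{def:reg} holds.

\medskip\noindent\emph{Case 2: steep points accumulate at $x_0$.} We first show that there is no shallow point $y$ near $x_0$. Let $r>0$ be the distance from such a point to the steep points, and let $\rho=r+t(y)$. There is a steep point at height $2\rho$ within distance $C\rho$ of $y$. So the model at scale $\rho$, about the wall point below $y$, is of the second type in Proposition \ref{prop:flat}. It has no mass on the wall. All points of $\spt V\cap B_r(y)$ therefore have $t\leq\rho/L$, which gives $r\geq\rho/2$ and
\[
\|V\|(B_r(y))\leq C(\tau+1/L)r^m.
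\]
This contradicts \eqref{eq:nosteep} and the monotonicity formula at $y$.

Now rescale about $x_0$ by a fixed small radius. From each point of $\spt V\cap\{t>0\}$ in a fixed ball, follow the gradient flow of $t$ up to a fixed large height. It arrives on the graph over one of the at most two half-hyperplanes of the model. This divides $\spt V\cap\{t>0\}$ there into at most two relatively open and closed pieces $\Sigma_j$. The points of $\Sigma_j\cap B_1$ are joined to one another in $\Sigma_j$ within a fixed larger ball. Since a half-ball is simply connected, $\Sigma_j$ is the boundary in $B_1\cap\{t>0\}$ of an open set $E_j$ into which $N$ points. Let $S_j$ be the trace of $E_j$ on the wall.

Let $X$ be tangential and supported in $B_1\setminus\{p\}$. On $\Sigma_j$ the gradient of $t$ is $-\sin\beta\,\dot N$. By minimality,
\[
\delta|\Sigma_j|(X)=\lim_{\rho\to0}\frac1\rho\int_{\Sigma_j\cap\{\rho<t<2\rho\}}\sin\beta\,(\cos\beta\,X\cdot\omega-\sin\beta\,X\cdot\nn).
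\]
Here $X\cdot\nn=O(\rho)$. Apply Proposition \ref{prop:young} with $f=1$ near $\theta$, and with $f=(\cos\beta-\cos\theta)^2$ near $\theta$. It shows that we may drop the last term and replace $\cos\beta$ by $\cos\theta$. The divergence theorem in $E_j$ then gives
\begin{equation}\label{eq:sheet}
\delta|\Sigma_j|(X)=\cos\theta\lim_{\rho\to0}\frac1\rho\int_{\Sigma_j\cap\{\rho<t<2\rho\}}\sin\beta\,X\cdot\omega=-\cos\theta\int_{S_j}\dv^\top X.
\end{equation}
So each $|\Sigma_j|+\cos\theta\,|S_j|$ is separately stationary for tangential fields.

Suppose that $x_0\in\overline{\Sigma_j}$. Then the corresponding half-hyperplane passes within $C(\tau+1/L)$ of $x_0$. The area of $\Sigma_j\cap B_1\cap\{t\leq1/L\}$ is at most $C(\tau+1/L)$. Hence $|\Sigma_j|+\cos\theta\,|S_j|$ is as close as we like to the varifold $V^\theta$ of Theorem \ref{thm:B}. By that theorem, $\overline{\Sigma_j}$ is a $C^{1,1/2}$ hypersurface with boundary near $x_0$, and it satisfies Young's law. Written as a graph in a horizontal direction, it solves the minimal surface equation with an oblique boundary condition. It is therefore smooth, by Schauder theory.

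Finally, sum \eqref{eq:sheet} over $j$, and compare with \eqref{eq:firstvar} by means of Proposition \ref{prop:young}. This shows that the wall part of $V$ is stationary for tangential fields, so $\lambda$ is constant near $x_0$. The tangent cone at $x_0$ is flat and contains a half-hyperplane. Hence $\lambda=0$ by Proposition \ref{prop:flat}, and case (b) of Definition \ref{def:reg} holds.
\end{proof}

\subsection{A counterexample of least density}

Define the compact set
\[
\cK=\{V\in\cC:\ \kappa\leq\delta_1\text{ on }\{t>2\},\quad e_n\in\spt V,\quad\kappa(e_n)\geq\delta_1\}.
\]

\begin{lem}\label{lem:pick}
Let $V^j$ be a sequence of rescalings converging to a flat limit. Suppose that there are points $z_j\to0$ with $\kappa_{V^j}(z_j)\geq\delta_1$. Then rescalings of the $V^j$, about wall points tending to $0$ and at radii tending to zero, subconverge to an element of $\cK$.
\end{lem}

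\begin{proof}
Let $h_j$ be the supremum of $t$ on $\{\kappa_{V^j}\geq\delta_1\}\cap B_1$. By Theorem \ref{thm:A}, $h_j\to0$. Start at $z=z_j$. Replace $z$ by $z'$ whenever there is a point $z'$ with
\[
\kappa(z')\geq\delta_1,\qquad t(z')>2t(z),\qquad|z'-z|\leq h_j^{-1/2}t(z).
\]
The heights at least double at each step. So the total displacement is at most $2h_j^{1/2}$, and the process stops. Rescale about the wall point below the final point $z$, at the radius $t(z)$.
\end{proof}

\begin{prop}\label{prop:empty}
The set $\cK$ is empty.
\end{prop}

\begin{proof}
If not, choose $V\in\cK$ which minimises $\Theta_\infty$. We claim that every wall point $x$ with a flat tangent cone is regular. By Proposition \ref{prop:small}, we may suppose that points with $\kappa\geq\delta_1$ accumulate at $x$. Lemma \ref{lem:pick} then gives $V'\in\cK$, which is a limit of rescalings of $V$ about points tending to $x$ and at radii tending to zero. By monotonicity,
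\[
\Theta_\infty(V')\leq\Theta(V,x)\leq\Theta_\infty(V).
\]
By the choice of $V$ these are equalities. So $V\lfloor_\HH$ is a cone with vertex $x$. The bound $\kappa\leq\delta_1$ on $\{t>2\}$ then holds everywhere, and $x$ is regular by Proposition \ref{prop:small}. This proves the claim.

By the claim, Proposition \ref{prop:stable} and Theorem \ref{thm:A}, we have $\cH^{m-2}(\sing V)=0$.

Let $\mathbf C\in\cC$ be a tangent cone of $V$ at infinity. It has $\kappa\leq\delta_1$ everywhere. So it is regular at its vertex, and therefore flat. If $\mathbf C$ is of the first type in Proposition \ref{prop:flat}, then it lies in the wall, and $V$ is flat by part 1 of Proposition \ref{prop:class}. If it is of the second type, then $V$ is flat by part 2 of Proposition \ref{prop:class} and part 2 of Theorem \ref{thm:C}. In either case we contradict $\kappa(e_n)\geq\delta_1$.
\end{proof}

\subsection{Proofs of the main results}

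\begin{proof}[Proof of Theorem \ref{thm:1}]
We first prove the following statement.
\begin{quote}
$(*)$ Let a sequence of rescalings $V^j$ converge to $V'\in\cC$, and let $x_j\to x$ be wall points. If $V'$ has a flat tangent cone at $x$, then $x_j$ is regular for $V^j$ for all large $j$.
\end{quote}
Otherwise, along a subsequence, each $x_j$ is a limit of points with $\kappa\geq\delta_1$, by Proposition \ref{prop:small}. Rescale about $x_j$ at suitable radii tending slowly to zero, so that the limit is the flat tangent cone. Lemma \ref{lem:pick} then contradicts Proposition \ref{prop:empty}.

Apply $(*)$ to a constant sequence $V'\in\cC$. Together with Proposition \ref{prop:stable} it gives $\cH^{m-2}(\sing V')=0$. Let $\mathcal S(V')$ be the set of wall points at which $V'$ has no flat tangent cone. Tangent cones are flat at any point near which $|A|$ is bounded. So by Proposition \ref{prop:class} and Theorem \ref{thm:C}, the set $\mathcal S(V')$ is empty if $m<m_\theta$, and has dimension at most $m-m_\theta$ otherwise.

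Now let $V$ be the original limit. Suppose that $\cH^k(\sing V\cap\partial\Omega)>0$ for some $k\geq0$ with $k>m-m_\theta$. Blow up at a point where this set has positive upper density with respect to the content $\cH^k_\infty$, along radii which realise that density. Let $V'\in\cC$ be the limit. By $(*)$, every limit of rescaled singular wall points lies in $\mathcal S(V')$. The content is upper semicontinuous under Hausdorff convergence of compact sets, so $\cH^k(\mathcal S(V'))>0$. This is a contradiction. Interior points are covered by Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The multiplicity is constant on each component $\Sigma$ of $M$. Suppose that $\partial\Sigma=\emptyset$. Then $\Sigma$ is a bounded minimal hypersurface which is closed in $\R^n\setminus\sing V$. It has bounded area ratios, and $\cH^{m-1}(\sing V)=0$ by Theorem \ref{thm:1}. So $|\Sigma|$ is stationary in $\R^n$. Testing with $X=x$ gives $m\cH^m(\Sigma)=0$, which is absurd.

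Thus every component has a boundary point, where the multiplicity is one by Definition \ref{def:reg}(b). Hence $V=|M|$. The convergence of the energy measures follows from Proposition \ref{prop:limit}. The identification with the phase boundary follows from the parity statement in Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Two smooth hypersurfaces agree to second order at $\cH^m$ a.e.\ point of their intersection. Applied to $M$ and $\partial\Omega$, this gives part 1. It also gives $\|V\|(\partial\Omega)=0$ when $\{H_{\partial\Omega}=0\}$ is null.

Suppose instead that $\Omega$ is mean convex. The wall points of type (a) form a closed subset of $M$, and this subset is open by the strong maximum principle. If it were non-empty, it would contain a component without boundary, contrary to Theorem \ref{thm:2}. So again $\|V\|(\partial\Omega)=0$.

In both cases Theorem \ref{thm:2} gives $\int_\Omega e_i\to|D\Phi(u_\infty)|(\Omega)$. Since $|\nabla\Phi(u_i)|\leq e_i$, the functions $\Phi(u_i)$ converge strictly in $BV(\Omega)$. Their traces therefore converge in $L^1(\partial\Omega)$, and the remaining assertions follow.
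\end{proof}

\appendix

\section{Regularity theorems used in the proofs}\label{sec:cited}

We state the three imported results in the form in which we use them. Part 1 of the first is from \cite{HT00}. Part 2 is from \cite{TW12}, and from \cite{G18} at the exceptional point. Part 3 is the sheeting theorem of \cite{SS81,W14}.

\begin{cited}\label{thm:A}
Let $V$ be the limit of an admissible sequence. The following hold in $O\cap\Omega_\infty$.
\begin{enumerate}
\item $V$ is stationary and integral. Its multiplicity is odd a.e.\ on $\partial^*\{u_\infty=1\}$, and even a.e.\ elsewhere.
\item Outside a closed set of dimension at most $n-8$, empty if $n\leq7$, the support of $V$ is a smooth embedded minimal hypersurface. On it, $\int|A|^2f^2\leq\int|\nabla f|^2$ for all compactly supported $C^1$ functions $f$.
\item If a sequence of such varifolds converges to $V$, then near each regular point of $V$ they consist of minimal graphs, with multiplicities, which converge smoothly.
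\end{enumerate}
\end{cited}

The second is due to De Masi, Edelen, Gasparetto and Li \cite[Theorems 1.11 and 1.15]{DEGL}. Put
\[
V^\theta=\big|\{x_1\sin\theta+x_n\cos\theta=0,\ x_n>0\}\big|+\cos\theta\,\big|\{x_n=0,\ x_1>0\}\big|.
\]

\begin{cited}\label{thm:B}
Let $0<\theta<\pi/2$. Let $g$ be a metric on $B_1$, let $V'$ be an integral $m$-varifold in $B_1\cap\HH$, and let $S\subset\partial\HH$. Suppose that $V'+\cos\theta\,|S|$ is stationary with respect to $g$ for tangential fields. Suppose also that it is sufficiently close to $V^\theta$ as a varifold, and that $g$ is sufficiently $C^1$-close to the Euclidean metric. Then, in a smaller ball of radius depending only on $n$ and $\theta$, the support of $V'$ is a $C^{1,1/2}$ graph over the half-hyperplane, and it meets $\partial\HH$ at the angle $\theta$.
\end{cited}

The third is due to Wang and Zhang \cite{WZ26}. Part 1 is contained in their Theorem 1.8. Part 2 is their sheeting theorem, Theorem 1.15, applied to $r_j^{-1}M$.

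\begin{cited}\label{thm:C}
Let $\mathcal S\subset\overline\HH$ be closed, with $\cH^{m-2}(\mathcal S)=0$. Let $M$ be a smooth two-sided minimal hypersurface, properly immersed in $\overline\HH\setminus\mathcal S$, which meets the wall exactly along $\partial M$, with $N\cdot e_n=\cos\theta$ there. Assume the following.
\begin{itemize}
\item $M$ is embedded, except that two sheets may touch on the wall with opposite directions $\omega$.
\item $M$ satisfies \eqref{eq:stability}, and $\cH^m(M\cap B_r)\leq Cr^m$ for all $r$.
\item $|M|+\cos\theta\,|S|$ is stationary for tangential fields, for some $S\subset\partial\HH$.
\end{itemize}
Then:
\begin{enumerate}
\item $|A|$ is locally bounded outside a closed set, which is empty if $m<m_\theta$ and has dimension at most $m-m_\theta$ otherwise.
\item Suppose that, for a horizontal unit vector $\omega_0$ and radii $r_j\to\infty$,
\[
r_j^{-m}\int_{M\cap B_{r_j}}\min_\pm\big|N-\cos\theta\,e_n\pm\sin\theta\,\omega_0\big|^2\to0.
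\]
Then $A\equiv0$.
\end{enumerate}
\end{cited}

\end{document}
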